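\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Classification of static spherically symmetric black holes in quadratic gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the fourth order vacuum equations of Einstein--Weyl gravity and of general quadratic gravity. We prove that a static, spherically symmetric, asymptotically flat black hole is either a Schwarzschild metric or a member of a single further one-parameter family, which crosses the Schwarzschild family exactly once. This family is parametrized by the mass, so there are at most two such black holes of any given mass. This confirms the two-branch picture found numerically by L\"u, Perkins, Pope and Stelle.
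\end{abstract}

\section{Introduction and main results}

The subject of this paper is the fourth order equation
\begin{equation}\label{ew}
\mathrm{Ric}=2\,\mathrm{Bach}
\end{equation}
for a Lorentzian metric in four dimensions. It is the Euler--Lagrange equation of the Einstein--Weyl action $\int(R-\frac12|\mathrm{Weyl}|^2)$, where any positive coupling can be brought to the value $\frac12$ by a choice of the unit of length. As recalled below, it also governs the static black holes of Stelle's quadratic gravity \cite{St}. In general relativity a static black hole is determined by its mass. We prove the corresponding classification for \eqref{ew} in spherical symmetry.

We write static, spherically symmetric metrics as
\begin{equation}\label{metric}
g=r(x)^2\left(-H(x)\,dt^2+\frac{dx^2}{H(x)}+g_{\mathbb S^2}\right),
\qquad f:=|\nabla r|^2=\frac{Hr'^2}{r^2}\,.
\end{equation}
By a \emph{black hole} we mean a solution of \eqref{ew} of this form such that $r>0$ and $H$ are smooth on an interval $[0,x_\infty)$, $H(0)=0$, $H>0$ on $(0,x_\infty)$, and
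\[
r\to\infty\,,\qquad f\to1\qquad\text{as } x\to x_\infty\,.
\]
We assume no rate of convergence, no monotonicity of $r$ and no non-degeneracy of the horizon $x=0$. Metrics related by $(x,H,t)\mapsto(\ell x,\ell^2H,t/\ell)$, $\ell>0$, are identified.

Every Schwarzschild metric of positive mass is a black hole, and Nelson \cite{Ne} argued that there are no others. L\"u, Perkins, Pope and Stelle \cite{LPPS1,LPPS2} found a sign error in that argument and discovered a second branch numerically. It meets the Schwarzschild branch at horizon radius $\approx0.876$, at the threshold of the Gregory--Laflamme instability \cite{GL,LPPS3}. Series representations were given in \cite{PSPP}, and the solution space and its stability were explored numerically in \cite{SZ,HZ}. Recently Goldstein and Jejjala \cite{GJ} gave a computer assisted proof that a non-Schwarzschild black hole exists. As they note in their Section 5.4, their argument does not give global uniqueness. To our knowledge it has remained open whether there are further branches, for instance excited or strongly nonlinear ones.

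We define $W$ and $V$ by $6W=2-H''$ and $V=\frac12r^2-W$. The reduction of \eqref{ew} obtained by Podolsk\'y, \v Svarc, Pravda and Pravdov\'a \cite{PSPP} reads, in our notation,
\[
rr''-2r'^2=-\tfrac16H^{(4)},\qquad
r^2-rr'H'-3Hr'^2=\tfrac16\big(H'H'''-\tfrac12H''^2+2\big),
\]
together with the trace equation $(Hr')'=Wr$. Equivalently,
\begin{equation}\label{sys}
H''=2-6W,\quad (Hr')'=Wr,\quad V''=3r'^2,\quad H'V'+3Hr'^2=2V+3W^2 .
\end{equation}
A subscript $0$ denotes a value at the horizon. We set
\[
\delta=W_0-1\,,\qquad S=\pi r_0^2-2\pi\delta=2\pi(V_0+1)\,.
\]
The Schwarzschild metrics have $\delta=0$, and $S$ is the Wald entropy, normalized as in \cite{LPPS1}.

Our first theorem classifies black holes by their entropy.

\begin{theorem}\label{thm1}
\begin{enumerate}
\item[(i)] Every black hole has $H'(0)>0$ and $r'>0$. There are $M\in\R$ and $\epsilon>0$ such that, after a rescaling of $t$, both $f$ and $-g_{tt}$ equal $1-2M/r+O(e^{-\epsilon r})$ as $r\to\infty$.
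\item[(ii)] There is $r_*\in(0,\sqrt2)$ with the following property. If $S<2\pi$ and $S\neq\pi r_*^2$, then there is exactly one non-Schwarzschild black hole with entropy $S$. For all other $S$ there is none.
\end{enumerate}
\end{theorem}

Let $g_S$ be the black hole from part (ii), and for $S=\pi r_*^2$ let $g_S$ be the Schwarzschild metric with horizon radius $r_*$. Denote by $M(S)$ the mass of $g_S$ and by $T(S)>0$ its Hawking temperature. The second theorem turns the classification into one by mass.

\begin{theorem}\label{thm2}
The horizon data of $g_S$ depend continuously on $S$, and $M'(S)=T(S)$ for $S\ne\pi r_*^2$. The function $M$ is an increasing homeomorphism of $(-\infty,2\pi)$ onto $(-\infty,M_{\max})$, where $r_*/2<M_{\max}\le10$. Consequently the black holes of mass $M$ are
\begin{enumerate}
\item[(a)] exactly one non-Schwarzschild metric, if $M\le0$;
\item[(b)] the Schwarzschild metric and exactly one other, if $0<M<M_{\max}$ and $M\neq r_*/2$;
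\item[(c)] only the Schwarzschild metric, if $M=r_*/2$ or $M\ge M_{\max}$.
\end{enumerate}
\end{theorem}

Both theorems remain true if a term $R^2/(6m_0^2)$, $m_0>0$, is added to the action and $R\to0$ is included in the conditions at infinity. This follows from an observation in \cite{Ne,LPPS1}. The trace equation is then $(Hr^2R')'=m_0^2r^4R$, so $(Hr^2RR')'\ge0$ and $R^2$ is non-decreasing. Hence $R\equiv0$, and the field equations reduce to \eqref{ew}.

The number $r_*$ is the bifurcation radius mentioned above, but no numerical information enters the proofs. The computations in \cite{LPPS1} suggest that the horizon radius, too, is monotone along the second branch. We do not prove this, and we do not treat metrics without spherical symmetry.

Let us compare the problem with the Einstein equations, where \eqref{metric} can be integrated explicitly. For \eqref{ew} the solutions with a regular horizon form a two-parameter family, and there is an exponentially growing mode at infinity. One has to determine all parameters for which this mode is absent, and there is no small quantity to expand in. We use three facts. First, three curvature components satisfy a linear system whose sign structure survives on an arbitrary background. This confines them to a cone and excludes excited states. Second, the linearization of \eqref{sys} has a monotone quadratic quantity, of Picone type, which allows at most one node (Lemma \ref{nodes}). Third, a comparison function built from the curvature of the solution itself decides whether this node occurs (Lemma \ref{Phi}). Together these show that all non-Schwarzschild black holes are crossed in the same direction in a shooting argument at fixed entropy.

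Sign conditions that propagate and force growth were used to reduce the free data of scalar fourth order equations in \cite{BCT,vdB,FK}, in \cite{FK} together with shooting between two open sets. Deducing uniqueness from the direction of crossing is the method of Coffman \cite{Co} and Kwong \cite{Kw}.

\section{Classification of solutions with a regular horizon}

In this section we characterize the black holes among the solutions of \eqref{sys} by sign conditions.

Some preliminary remarks are in order. If $H(0)=H'(0)=0$, then the second and fourth equations in \eqref{sys} give $W_0=V_0=0$, contradicting $r_0>0$. So we may normalize $H'(0)=1$, and then
\begin{equation}\label{hor}
r'(0)=W_0r_0\,,\qquad V'(0)=2V_0+3W_0^2\,.
\end{equation}
The first three equations in \eqref{sys} imply that the two sides of the fourth differ by a constant. Thus \eqref{sys} is equivalent to \eqref{hor} together with
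\begin{equation}\label{int}
\begin{gathered}
H=x+\int_0^x(x-\xi)(2-6W)\,d\xi\,,\qquad r'=\frac1H\int_0^xWr\,d\xi\,,\\
V=V_0+V'(0)x+3\int_0^x(x-\xi)r'^2\,d\xi\,.
\end{gathered}
\end{equation}
A contraction argument for $(r,V)$, on a short interval or a small complex disc, gives a unique local solution for all data $(r_0,V_0)$ with $r_0>0$. It is analytic in $x$ and in the data. For $\delta=0$ it is the Schwarzschild solution, $W=1-f=r_0/r$. We will often use that \emph{$V$ is convex}.

Let $\cP=\{(r_0,V_0):r_0>0,\ W_0>0\}$. For data in $\cP$ we follow the solution as long as $H>0$ and $r'>0$. We use the variable $\tau=\ln(r/r_0)\in[0,\tau_{\max})$, and a dot denotes $d/d\tau$. Put
\begin{equation}\label{vars}
\begin{gathered}
w=W/r^2,\qquad y=f/r^2,\\
a=w+y-r^{-2},\qquad b=\dot y+2y-w,\qquad c=-\dot w-3w,\\
D=1+w+c,\qquad k=w-b-2y .
\end{gathered}
\end{equation}
Note that $V<0$ means $w>\frac12$. From the definitions and $(Hr')'=Wr$ we get
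\begin{equation}\label{dict}
\frac{rr''}{r'^2}=2+\frac by,\quad H'r'=r^3k,\quad V'=rr'D,\quad W'=-rr'(w+c),\quad W''=\frac by\,r'^2 .
\end{equation}
The other three equations in \eqref{sys} become
\begin{equation}\label{kD}
\begin{gathered}
\dot k=2r^{-2}-6w+(b/y-1)k,\qquad \dot D=3-(3+b/y)D,\\
kD+3y=(1-2w)r^{-2}+3w^2 .
\end{gathered}
\end{equation}
The functions $a,b,c$ vanish identically when $\delta=0$. Hence
\[
(A,B,C):=\delta^{-1}(a,b,c)
\]
extends analytically to $\delta=0$. By \eqref{vars} and \eqref{kD},
\begin{equation}\label{lin}
\dot A=-2A+B-C,\quad \dot B=2A-C-\Big(1+\frac{w-b}y\Big)B,\quad \dot C=-2C-\frac Dy B,
\end{equation}
and there is a constraint, which we record in two equivalent forms:
\begin{equation}\label{con}
DB=(1-2w)A+(w-2y)C,\qquad (1-2w)(A-B)=3wB-kC .
\end{equation}
At $\tau=0$ we have $y=0$, $\dot y=w_0$ and
\begin{equation}\label{init}
A=r_0^{-2},\qquad B=0,\qquad \dot B=\frac A{2w_0},\qquad C=\Big(2-\frac1{w_0}\Big)A .
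\end{equation}
Since \eqref{lin} is linear, $A,B,C$ never vanish simultaneously. We also note that
\begin{equation}\label{feq}
\dot f=r^2(w+b)=1-f+\delta r^2(A+B),\qquad W=1-f+\delta r^2A .
\end{equation}

The main result of this section involves the disjoint open sets
\[
\Omega_0=\{0<B<C\},\quad \Omega_+=\{A>0,\ B>0,\ C<B\},\quad \Omega_-=\{B<0,\ C>0,\ C>2A\}.
\]

\begin{proposition}\label{tri}
The set $\cP$ is the disjoint union of three sets $\cP_0$, $\cP_+$, $\cP_-$, on which, respectively,
\begin{enumerate}
\item[(a)] $(A,B,C)\in\Omega_0$ and $A>B$ for all $\tau>0$;
\item[(b)] $(A,B,C)$ enters $\Omega_+$ and stays there, and $A>0$ for all $\tau$;
\item[(c)] $(A,B,C)$ enters $\Omega_-$ and stays there, and $C>0$ for all $\tau$.
\end{enumerate}
A solution that meets $\Omega_\pm$ has data in $\cP_\pm$, so these two sets are open. Data with $V_0\ge0$ lie in $\cP_+$. A solution with $\delta\neq0$ is a black hole if and only if its data lie in $\cP_0$.
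\end{proposition}

The proof rests on four lemmas. The first shows that the restriction to $\cP$ and to $r'>0$ loses nothing.

\begin{lemma}\label{throat}
Every black hole has $W_0>0$ and $r'>0$.
\end{lemma}

\begin{proof}
Otherwise there is a point where $W\le0$, $r'\le0$ and $V'>0$. Indeed, if $W_0\le0$ this holds at $x=0$ by \eqref{hor}. If $W_0>0$, then at the first zero of $r'$ we have $Wr=Hr''\le0$, hence $V>V_0$, and $V'>0$ by convexity. From such a point on, $V'>0$, and the relations $W'=rr'-V'$ and $(Hr')'=Wr$ keep $W$ and $r'$ negative. This contradicts $r\to\infty$.
\end{proof}

\begin{lemma}\label{cone}
Suppose that $(A,B,C)\in\Omega_0$ on $(0,\tau_1)$, where $\tau_1<\tau_{\max}$. Then $A>B$ on $[0,\tau_1)$ and $3w>k$ on $[0,\tau_1]$. If $\delta<0$, then $w+b>0$ on $[0,\tau_1]$.
\end{lemma}

\begin{proof}
Let $\delta<0$ and consider a first zero of $w+b$. There $w+c\le0$, that is, $W'\ge0$. By \eqref{dict}, $W$ is concave, so $W'\ge0$ up to this point. Since $(H'^2-2HH'')'=12HW'$, we obtain $H'^2-2HH''>0$, which means $k^2+4y(3w-r^{-2})>0$. For $b=-w$ this reads $w^2+ya>0$. But then
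\[
\dot w+\dot b=-2(w+c)+2(w^2+ya)/y>0\,,
\]
which is impossible at a first zero. So $w+b>0$, and in particular $w>0$.

Next, $3w-k=2(w+y)+b$ is positive as long as $A\ge0$. For $\delta<0$ this follows from what we just proved, and for $\delta\ge0$ from $w+y=r^{-2}+a$. Finally,
\[
\dot A-\dot B=-4(A-B)+kB/y\,.
\]
At a first zero of $A-B$ in $(0,\tau_1)$ we would have $k\le0$, and \eqref{con} would give $3wB=kC\le kB$, a contradiction.
\end{proof}

\begin{lemma}\label{exit}
If $V_0\ge0$, then $(A,B,C)\in\Omega_+$ for all $\tau>0$. If $V_0<0$, then $(A,B,C)$ starts in $\Omega_0$. If it first leaves $\Omega_0$ at $\tau_1$, then it lies in $\Omega_+$ for all $\tau>\tau_1$ or in $\Omega_-$ for all $\tau>\tau_1$.
\end{lemma}

\begin{proof}
By \eqref{init} and \eqref{lin}, for small $\tau>0$ the solution lies in $\Omega_0$ if $V_0<0$ and in $\Omega_+$ if $V_0\geq0$. At $\tau_1$ we have $A\ge B$, and either $C=B>0$ or $B=0$.

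\emph{Case 1: $C=B>0$ at $\tau_1$, or $V_0\ge0$.} In the first situation \eqref{con} gives $(1-2w)(A-B)=(3w-k)B>0$, so $V(\tau_1)>0>V_0$. In the second put $\tau_1=0$ and note that $V'(0)>0$. In both, convexity gives $w<\frac12$ for $\tau>\tau_1$. If $\delta<0$, then $w+c>0$ at $\tau_1$, by Lemma \ref{cone} or by \eqref{init}. This persists as long as $B>0$, since $W$ is then concave. So $c>-\frac12$ there.

At a point with $C=B>0$ and $A>0$ we therefore have $1+2c>0$, whatever the sign of $\delta$, and
\[
\dot C-\dot B=-2A-(1+2c)B/y<0\,.
\]
Thus the solution enters $\Omega_+$ and cannot leave through $C=B>0$. In $\Omega_+$ the function $r^2A$ increases, and at $B=0\ge C$ we have $\dot B>0$. Hence the solution stays in $\Omega_+$.

\emph{Case 2: $B=0$ at $\tau_1$.} The function $Z=C-2A$ satisfies
\begin{equation}\label{Z}
\dot Z=4A-(2+D/y)B\,,
\end{equation}
and $\dot B=-Z$ wherever $B=0$. So $Z(\tau_1)\ge0$. If $Z(\tau_1)=0$, then $A>0$ and $\ddot B=-4A<0$ there, contradicting $B>0$ before $\tau_1$. Thus $Z(\tau_1)>0$, $C(\tau_1)>0$, and the solution enters $\Omega_-$. Suppose it first leaves at $\tau_2$.

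Assume $Z(\tau_2)=0$. Then $A\ge0\ge B$ at $\tau_2$, not both zero. If $D(\tau_2)\ge0$, then \eqref{Z} gives $\dot Z>0$, which is impossible. If $D(\tau_2)<0$, then convexity gives $D<0$ and $w>\frac12$ on $[0,\tau_2]$. In particular $c(0)<0$, so $\delta<0$ and $b\ge0$ on $[\tau_1,\tau_2]$. At $\tau_1$, \eqref{con} yields
\[
(w-2y)C=(2w-1)A<(w-\tfrac12)C\,,
\]
that is, $y>\frac14$. As $\dot y>\frac12-2y$, also $y(\tau_2)>\frac14$. At $\tau_2$, \eqref{con} reads $DB=(1-4y)A$, and the signs force $A=B=0$, a contradiction.

So $Z(\tau_2)>0$, which excludes $B(\tau_2)=0$. The remaining possibility is $C=0$ with $A<0$ and $B<0$. Then $y\dot C=-(1+w)B=-(1-2w)A$. At least one of $1+w$ and $1-2w$ is positive, so $\dot C>0$. This is impossible as well.
\end{proof}

\begin{lemma}\label{decay}
Suppose that $(A,B,C)\in\Omega_0$ on $(0,\tau_{\max})$. Then $\tau_{\max}=\infty$, and for large $r$ the ratio $C/(rA)$ lies between two positive constants. Moreover, there are $\epsilon\in(0,\frac12]$, $M\in\R$ and $\lambda>0$ such that
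\[
A,B,C=O(e^{-\epsilon r}),\qquad f=1-2M/r+O(e^{-\epsilon r}),\qquad r'/r^2=\lambda+O(e^{-\epsilon r}).
\]
These estimates are locally uniform in the data.
\end{lemma}

\begin{proof}
We have $0<B<A$, and $r^2A$ decreases from $1$. By \eqref{feq}, $f$ and $W$ are bounded. Also $f$ is bounded below away from the horizon, because $\dot f\ge1-f$ for $\delta\ge0$, and $\dot f>0$ for $\delta<0$ by Lemma \ref{cone}. The equation $y\dot C=-(1-2w)A-wC$ prevents $C$ from blowing up. Since $r'$ and $H$ are recovered from \eqref{dict} and \eqref{metric}, we get $\tau_{\max}=\infty$.

The ratio $q=C/A$ satisfies
\begin{equation}\label{q}
\dot q=q^2+\Big(2-\frac BA-\frac Wf\Big)q-\frac{r^2-2W}f\,.
\end{equation}
So $p=q/r$ satisfies $dp/dr=p^2-1/f+O((1+p)/r)$. For large $r$, a small value of $p$ would make $p$ negative later, and a large value would make it blow up. This proves the bounds on $p$. Since $d\ln(r^2A)/dr=-p+O(1/r)$, exponential decay follows. Integrating \eqref{feq} and \eqref{dict}, we obtain the remaining claims with
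\begin{equation}\label{Mlam}
2M=r_0-\int_{r_0}^\infty r^2(a+b)\,dr\,,\qquad \lambda=\frac{W_0}{r_0}\exp\int_0^\infty\frac by\,d\tau\,.
\end{equation}
All constants used are locally uniform in the data.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tri}]
Everything except the last sentence follows from Lemmas \ref{cone} and \ref{exit}. Data in $\cP_0$ give black holes by Lemma \ref{decay}.

Conversely, a black hole with $\delta\ne0$ has data in $\cP$ and $\tau_{\max}=\infty$ by Lemma \ref{throat}. Since $f\to1$, \eqref{feq} shows that $r^2(A+B)$ cannot stay away from zero for large $\tau$. This excludes $\cP_+$, since in $\Omega_+$ we have $B>0$ and $r^2A$ is positive and increasing. In $\Omega_-$ we have $B<0$ and $r^2A$ decreases, so for data in $\cP_-$ the function $A$ would have to stay positive. Then $W$ is bounded and $V\to\infty$, so $D>0$ eventually. By \eqref{Z}, $C\ge Z$ is then bounded below by a positive constant. Hence $r^2A\to-\infty$, a contradiction.
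\end{proof}

\section{Non-degeneracy at fixed entropy}

Throughout this section we fix data $(r_0,V_0)\in\cP_0$ with $\delta\neq0$. Thus $a$, $b$, $c$, $a-b$ and $c-b$ all have the sign of $\delta$ for $\tau>0$, and $x_\infty<\infty$ by Lemma \ref{decay}. Our goal is the following statement.

\begin{proposition}\label{cross}
For all sufficiently small $s>0$ we have $(r_0\pm s,V_0)\in\cP_\pm$.
\end{proposition}

A variation $(u,v,h)$ of $(r,V,H)$ satisfies, with $\omega=ru-v$,
\begin{equation}\label{var}
\begin{gathered}
h''=-6\omega,\qquad (Hu'+hr')'=Wu+r\omega,\qquad v''=6r'u',\\
h'V'+H'v'+3hr'^2+6Hr'u'=2v+6W\omega .
\end{gathered}
\end{equation}
The last equation says that
\[
K=hV'+2Hv'-H'v-6Hr'u
\]
is constant. Translations and dilations of $x$ give the solutions
\[
G_\zeta=(\zeta r',\ \zeta V',\ \zeta H'-2\zeta'H),\qquad \zeta \text{ an affine function of } x,
\]
which have $K=0$. A hat denotes the variation of a quantity at fixed $r$. It does not change when $G_\zeta$ is added. We have
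\begin{equation}\label{K}
K=\frac{r^5}{r'}\big(D\hat y+2y\hat D+k\hat w\big).
\end{equation}
To check this at a given point, add $G_\zeta$ so that $u=u'=0$ there. Then $v=-r^2\hat w$, $v'=rr'\hat D$ and $h=r^4\hat y/r'^2$.

Let $P=(u,v,h)$ be the derivative of the solution with respect to $r_0$ at fixed $V_0$. At $x=0$ we have $u=1$, $v=h=0$ and $v'=6r'$, so $K=0$. We set
\[
\eta=\frac{V'u-r'v}r=rr'\hat w\,.
\]
Then
\begin{equation}\label{eta0}
\eta(0)=V'(0)/r_0\,,\qquad\text{and}\qquad (r\eta)'(0)=-3r'(0)^2\quad\text{if } V'(0)=0\,.
\end{equation}
With $\varepsilon=b/y$, the relations \eqref{vars}, \eqref{K} and \eqref{lin} give
\[
rr'\hat D=(1+\varepsilon)\eta-\dot\eta,\qquad rr'D\hat y=2y\dot\eta-(w+b)\eta,\qquad y\dot\varepsilon=2a-c-(2w-y)\varepsilon .
\]
By \eqref{kD}, $y(\dot D+D)+wD=(1-2w)r^{-2}+3w^2$. Inserting the above into the variation of this identity we find that, where $D\ne0$,
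\begin{equation}\label{L}
L\eta:=-y\ddot\eta-\Big(w+y-\frac{6y}D\Big)\dot\eta+\Big(1-\frac{3(w+b)}D\Big)\eta=0\,.
\end{equation}
For large $r$ this has the form $\eta_{rr}+o(1)\eta_r=(1+o(1))\eta$. Since $\eta$ is analytic and not identically zero, the associated Riccati equation shows that $\eta_r/\eta$ tends to $1$ or to $-1$. By a \emph{node} we mean a zero of $\eta$ in $(0,x_\infty)$, or the point $x_\infty$ if $\eta_r/\eta\to-1$.

\begin{lemma}\label{nodes}
There is at most one node. If $V'(0)\le0$, there is none.
\end{lemma}

\begin{proof}
\emph{Step 1.} For a solution of \eqref{var} put
\[
J=u(Hu'+hr')-\frac{Hr'}ru^2+\frac16(h'v-hv')\,.
\]
Then
\[
J'=Hr^2\big((u/r)'\big)^2+\omega^2 .
\]
If $J'$ vanishes on an interval, then $u=\theta r$ and $v=\theta r^2$ there, with $\theta$ constant. Now $v''=6r'u'$ gives $\theta b=0$, so $\theta=0$. By analyticity, $J$ is therefore strictly increasing unless $u\equiv v\equiv0$. Linear combinations of $P$ and $G_x$ have $J(0)=0$. So every non-trivial such combination has $J>0$ for $x>0$.

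\emph{Step 2. If $x_2$ is a node, there is $\zeta$ such that $J(P+G_\zeta)<0$ on $[0,x_2)$.}

By Step 1 it suffices to arrange $J\to0$ at $x_2$. If $x_2<x_\infty$, we choose $\zeta(x_2)$ so that $u=v=0$ at $x_2$, and then $\zeta'$ so that $h=0$ there.

If $x_2=x_\infty$, put $z=u/r'$. Then
\[
v=zV'-r^2\hat w,\qquad h=zH'-2z'H+r^4\hat y/r'^2,
\]
and $v''=6r'u'$ becomes $V'z''=(r^2\hat w)''$. Here $\eta,\dot\eta,\ddot\eta$ decay exponentially in $r$, and all coefficients grow at most polynomially. So after adding a suitable $G_\zeta$, the functions $z$ and $z'$ decay exponentially. The same follows for $u,u',v,v',h$, and for $h'$ by the last equation in \eqref{var}. Hence $J\to0$.

\emph{Step 3. If $x_1<x_\infty$ is a node, then $J(P+G_\zeta)(x_1)\ge0$ for all $\zeta$, and $V'(x_1)>0$.}

Let $\mathcal X$ be the span of $P$ and the $G_\zeta$. Its elements have $K=0$ and, at $x_1$, $v=uV'/r'$. We claim that on $\mathcal X$ the value $J(x_1)$ depends only on $(u,h)(x_1)$. Indeed, let $(\tilde u,\tilde v,\tilde h)\in\mathcal X$ have $\tilde u=\tilde h=0$ at $x_1$. There $\tilde v=0$, then $\tilde v'=0$ since $K=0$, and $\tilde h'V'+6Hr'\tilde u'=0$ by \eqref{var}. Adding this element changes $J(x_1)$ by
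\[
uH\tilde u'+\tfrac16v\tilde h'=\frac u{6r'}\big(6Hr'\tilde u'+\tilde h'V'\big)=0\,.
\]
So $J(x_1)$ is a quadratic form in $(u,h)(x_1)\in\R^2$. By Step 1 it is positive definite on the two-dimensional span of $P$ and $G_x$. This span is therefore mapped onto $\R^2$, and the form is positive definite on $\R^2$. This proves the first claim. For the second, $G_{x-x_1}$ has $(u,h)=(0,-2H)$ and $J=HV'/3$ at $x_1$.

Steps 2 and 3 show that there cannot be two nodes.

\emph{Step 4.} Let $V'(0)\le0$, and now let $x_1\ge0$ be the zero of $V'$. Suppose that $x_2$ is a node. By Step 3, $x_2>x_1$, so Step 2 gives $\zeta$ with $J(P+G_\zeta)(x_1)<0$. If $x_1=0$, this contradicts the directly computed value
\[
J(P+G_\zeta)(0)=\tfrac12\zeta(0)^2r'(0)^2 .
\]
If $x_1>0$, we note that adding $\theta G_{x-x_1}$ to $P+G_\zeta$ changes $J(x_1)$ by
\[
\frac\theta6\big(2Hv'-H'v-6Hr'u\big)=\frac\theta6K=0\,.
\]
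We choose $\theta$ so that $\zeta+\theta(x-x_1)$ is a multiple of $x$. Then Step 1 gives $J(x_1)>0$, again a contradiction.
\end{proof}

It remains to decide whether a node occurs when $V'(0)>0$. In this case $D>0$ everywhere. We introduce
\[
X=(1+w)a+2yc\,,\qquad \Phi=(c-b)X-ac\,.
\]
From \eqref{lin} and \eqref{con},
\begin{equation}\label{X}
\dot X=-3X-c(1+a-b),\qquad \dot c-\dot b=-(c-b)-2a-(1+b+c)\,b/y\,.
\end{equation}
Together with $(1+b+c)X-Da=\Phi+2yc+2bX$, this gives
\begin{equation}\label{Phieq}
\dot\Phi=-\Big(4+\frac by\Big)\Phi-\Psi,\qquad \Psi:=2X\Big(a+\frac{b^2}y\Big)+2bc+c(c-b)(a-b).
\end{equation}

\begin{lemma}\label{Phi}
If $V'(0)>0$, then $X$ has the sign of $\delta$ and $\Phi>0$ for all $\tau\geq0$.
\end{lemma}

For $\delta>0$ this is immediate. By \eqref{X}, $r^3X$ decreases to zero, so $X>0$ and $\Psi>0$. Then $r^2r'\Phi$ decreases to zero by \eqref{Phieq} and \eqref{dict}. For $\delta<0$ the cubic terms in $\Psi$ have the wrong sign, and we defer that case to the appendix.

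\begin{corollary}\label{grow}
We have $\eta_r/\eta\to1$, and $\eta$ has the sign of $\delta$ for large $r$.
\end{corollary}

\begin{proof}
If $V'(0)\le0$, then $c(0)<0$, so $\delta<0$, and the claim follows from \eqref{eta0} and Lemma \ref{nodes}. Let $V'(0)>0$, so that $\eta(0)>0$. Define $\psi$ by $\dot\psi/\psi=-c/X$ and $\psi(0)=1$. Then $0<\psi\le1$ and $\dot\psi=O(r)$. By \eqref{X} and $y\dot c=-(1-2w)a-wc$,
\[
\frac{y\ddot\psi}\psi=\frac{(1-2w)a+(w-3y)c}X-\frac{yc^2(a-b)}{X^2}\,,
\]
and therefore
\[
\frac{L\psi}\psi=\frac{3\Phi}{DX}+\frac{yc^2(a-b)}{X^2}\,.
\]
By Lemma \ref{Phi}, $L\psi$ has the sign of $\delta$. With $\rho=yr^3/(D^2r'^3)$, the Wronskian $I=\rho(\psi\dot\eta-\dot\psi\eta)$ satisfies $I(0)=0$ and $\dot I=\rho\,\eta\,L\psi/y$.

If $\delta>0$, then $I$ and $\eta/\psi$ increase as long as $\eta>0$. So $\eta$ stays positive, and it cannot decay exponentially, as this would give $I\to0$.

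If $\delta<0$ and $\eta$ stayed positive, then $I$ would be negative and decreasing. As $\rho\psi^2$ is bounded, we would get $\eta/\psi\to-\infty$. So $\eta$ has a zero, which is simple by \eqref{L}. By Lemma \ref{nodes} there is no further node.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cross}]
Put $E=r^2a$ and $F=rc$. Then $W=1-f+E$, $D=1+w+F/r$, and by \eqref{con}
\[
e:=r^2b=D^{-1}\big((1-2w)E+(W-2f)F/r\big).
\]
Thus, for large $r$, we have the closed system
\begin{equation}\label{far}
E_r=-F+\frac er\,,\qquad F_r=-\frac{De}f-\frac Fr\,,\qquad f_r=\frac{1-f+E+e}r\,.
\end{equation}
In terms of $Y=(E-F,\,E+F,\,f-1)$ it reads
\[
Y_r=\mathrm{diag}(1,-1,0)\,Y+N(r,Y)\,.
\]
We use the maximum norm. There are $\sigma>0$ and $R$ such that $N$ is $\frac1{10}$-Lipschitz in $Y$ for $|Y|\le\sigma$ and $r\ge R$. In this region the difference of two solutions cannot leave the cone $|Y_1|>2\max(|Y_2|,|Y_3|)$, and inside the cone its first component grows exponentially.

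By Corollary \ref{grow}, $\hat W=r\eta/r'$ eventually has the sign of $\delta$, and $\hat W_r/\hat W\to1$. We have $\hat F=-\hat W_r-\hat W/r$, and \eqref{K} gives $\hat f=O(\hat W/r)$. Hence $\hat Y=\hat W\big((2,0,0)+o(1)\big)$. We enlarge $R$ so that $\hat Y(R)$ lies in the cone, with first component of the sign of $\delta$, and so that the given solution has $|Y|\le\sigma/10$ for $r\geq R$.

For small $s>0$, the difference between the solution with data $(r_0\pm s,V_0)$ and the given one then lies in the cone at $r=R$. Its first component has the sign of $\pm\delta$ and grows until its modulus is $\sigma/2$. At that point the perturbed solution has $|Y_1|>|Y_2|$, and $Y_1$ has the sign of $\pm\delta$. Thus $\pm A>0$ and $\pm C<0$. By Proposition \ref{tri}, $C<0$ occurs only in $\cP_+$, and $A<0$ only in $\cP_-$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm1}}

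Part (i) follows from the remark before \eqref{hor}, Lemma \ref{throat}, Proposition \ref{tri} and Lemma \ref{decay}, since $-g_{tt}=fr^4/r'^2$. For part (ii) we have to determine $\cP_0$, which is contained in $\{V_0<0\}=\{S<2\pi\}$.

\emph{Step 1: small $r_0$.} The functions $(\bar A,\bar B,\bar C)=r^2(A,B,C)$ satisfy
\begin{equation}\label{bar}
\dot{\bar A}=\bar B-\bar C,\quad
\dot{\bar B}=2\bar A-\bar C+\Big(1-\frac{W-\delta\bar B}f\Big)\bar B,\quad
\dot{\bar C}=-\frac{r^2+W+\delta\bar C}f\,\bar B .
\end{equation}
Their initial values are $(1,0,2-r_0^2/W_0)$, and $\dot{\bar B}(0)=r_0^2/(2W_0)$. Written for $r/r_0$, the equations \eqref{hor}, \eqref{int} depend analytically on $(r_0^2,W_0)$, including at $r_0=0$. For $W_0>0$ and small $\tau$, so do $\bar A,\bar B,\bar C$. At $r_0=0$, \eqref{bar} and $f=W_0\tau+O(\tau^2)$ give
\[
\bar A=1-2\tau+O(\tau^2),\qquad \bar B=-\tfrac43\tau^2+O(\tau^3),\qquad \bar C=2+O(\tau^2),
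\]
which lies in $\Omega_-$ for small $\tau>0$. Hence the data belong to $\cP_-$ when $r_0$ is small and $W_0$ stays in a compact subset of $(0,\infty)$.

\emph{Step 2: large $r_0$.} Written for $r_0^2x$, $r_0^2H$, $r/r_0$ and $V/r_0^2$, the same equations depend analytically on $(r_0^{-2},w_0)$, including at $r_0^{-2}=0$. So do the functions \eqref{vars}, for small $\tau$. As $r_0\to\infty$ with $V_0$ fixed, we have $\delta>0$ and $(r_0^{-2},w_0)\to(0,\frac12)$. The limiting solution has $a(0)=\dot b(0)=\frac12$, $c(0)=0$ and $\dot c(0)=-\frac32$. So for large $r_0$ the function $C$ takes negative values, and the data lie in $\cP_+$.

\emph{Step 3: the curve $\delta=0$.} On this curve small $r_0$ belong to $\cP_-$, and $r_0\ge\sqrt2$ belong to $\cP_+$ because $V_0\ge0$ there. By connectedness some $r_*\in(0,\sqrt2)$ belongs to $\cP_0$.

Suppose that two radii had this property. In \eqref{bar} the coefficients $W=1-f=e^{-\tau}$ do not depend on $r_0$. Subtract the solution with the smaller radius from the other. The differences of $\bar A$, $\bar B$ and $-\bar C$ are positive for small $\tau>0$. They solve a linear system with non-negative off-diagonal coefficients and a non-negative source, so they stay positive. Then the difference of the $\bar A$ is positive and increasing, contradicting Lemma \ref{decay}.

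Thus $r_*$ is unique. On the curve $\delta=0$, the radii $r_0<r_*$ lie in $\cP_-$ and the radii $r_0>r_*$ in $\cP_+$. Put $V_*=\frac12r_*^2-1$.

\emph{Step 4: lines of constant entropy.} Fix $V_0<0$ with $V_0\neq V_*$. By Steps 1 and 2, the set of $r_0$ with $(r_0,V_0)\in\cP_0$ is compact and non-empty. Each of its points has $\delta\ne0$. By Proposition \ref{cross} it is isolated, with $\cP_-$ immediately to its left and $\cP_+$ immediately to its right. The open interval between two consecutive points would be covered by the disjoint open sets $\cP_\pm$ and would meet both, which is impossible. So there is exactly one point $r_0=\varrho(V_0)$. All smaller $r_0$ lie in $\cP_-$ and all larger ones in $\cP_+$.

Finally let $V_0=V_*$, and suppose that $(r_1,V_*)\in\cP_0$ with $r_1>r_*$. By Proposition \ref{cross} there is $r_2\in(r_*,r_1)$ with $(r_2,V_*)\in\cP_-$. For $V_0$ slightly above $V_*$, the point $(r_2,V_0)$ is still in $\cP_-$. The point with $\delta=0$ on that line lies to its left and, by Step 3, in $\cP_+$. This contradicts the ordering just proved. The case $r_1<r_*$ is excluded in the same way, using $V_0$ slightly below $V_*$. So the conclusion also holds on this line, with $\varrho(V_*)=r_*$.

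We have shown that $\cP_0$ is the graph of a function $\varrho$ on $(-\infty,0)$, and that it meets $\{\delta=0\}$ only at $V_*$. Since $S=2\pi(V_0+1)$, part (ii) follows from Proposition \ref{tri}. \qed

\subsection{Proof of Theorem \ref{thm2}}

The function $\varrho$ is continuous, because the regions on both sides of its graph are open. By \eqref{Mlam} and the uniformity in Lemma \ref{decay}, $M$ and $\lambda$ are continuous as well. Since $H'(0)=1$ and $-g_{tt}\to\lambda^{-2}$, the temperature is $T=\lambda/(4\pi)$. We claim that
\begin{equation}\label{first}
dM/dV_0=\lambda/2\qquad\text{for } V_0\ne V_*\,,
\end{equation}
which is the identity $M'(S)=T(S)$.

Let $V_n\to V_0$ with $V_n\neq V_0$, and let $s_n$ be the distance between $(\varrho(V_n),V_n)$ and $(\varrho(V_0),V_0)$. Along a subsequence, the differences of the data divided by $s_n$ converge to a unit vector $(u_0,v_0)$. Let $(\xi_n,\phi_n)\in\R^2\times\R$ be the corresponding difference quotients of the solutions $Y$ of \eqref{far}. They converge locally to the variation $\hat Y$ in the direction $(u_0,v_0)$.

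The function $e$ and the first two right sides in \eqref{far} vanish when $E=F=0$. Hence, for $r\ge R$ with $R$ large, and uniformly in $n$,
\[
\big|(\xi_n)_r-\mathrm{diag}(1,-1)\xi_n\big|\le\tfrac1{10}|\xi_n|+O(e^{-\epsilon r})|\phi_n|,\qquad
(r\phi_n)_r=O\big(|\xi_n|+e^{-\epsilon r}|\phi_n|\big),
\]
after decreasing $\epsilon$ if necessary. The quantities $m_n=\sup_{r\ge R}e^{\epsilon(r-R)}|\xi_n|$ and $l_n=\sup_{r\ge R}|r\phi_n|$ are finite by Lemma \ref{decay}. We integrate the first component of $\xi_n$ from infinity and the other equations from $R$. This gives, with constants independent of $n$ and $R$,
\[
m_n\lesssim|\xi_n(R)|+e^{-\epsilon R}l_n\,,\qquad l_n\lesssim R|\phi_n(R)|+m_n+e^{-\epsilon R}l_n\,.
\]
For a fixed large $R$, it follows that $m_n$ and $l_n$ are bounded. So $\hat E$ and $\hat F$ decay exponentially, and by dominated convergence
\[
\lim_{r\to\infty}r\hat f=-2\hat M,\qquad \hat M:=\lim_{n\to\infty}\frac{M(V_n)-M(V_0)}{s_n}\,.
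\]
In particular $v_0\ne0$, since the variation at fixed $V_0$ grows exponentially by Corollary \ref{grow}. Now we evaluate the constant $K$ for this variation. At the horizon $K=-v_0$, and at infinity \eqref{K} gives $K=-2\hat M/\lambda$. Thus $\hat M/v_0=\lambda/2$ for every such subsequence, which proves \eqref{first}. Hence $M$ is strictly increasing.

It remains to find the range of $M$. For $V_0\le-1$ we have $\delta>0$, so \eqref{Mlam} gives
\[
\lambda>\frac{W_0}{r_0}=\frac{r_0}2+\frac{|V_0|}{r_0}\ge\sqrt{2|V_0|}\,.
\]
Therefore $M\to-\infty$ as $V_0\to-\infty$.

For $V_*<V_0<0$ the point with $\delta=0$ lies in $\cP_+$, so the black hole has $-1<\delta<0$ and $r_0<\sqrt2$. By \eqref{feq} and Lemma \ref{cone}, $f$ and $W$ take values in $[0,1]$. For $r\ge5$, \eqref{q} then gives $\dot q\le q^2+2q-23$. As $q$ stays positive, we must have $q>3$ there, and so $r^4A$ decreases for $r\ge5$. Thus $r^2B<r^2A\le\min(1,25/r^2)$, and \eqref{Mlam} yields $M\le10$.

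Since $M(V_*)=r_*/2$, we obtain $r_*/2<M_{\max}\le10$. The list (a)--(c) now follows from Theorem \ref{thm1}. \qed

\section{Appendix: Proof of Lemma \ref{Phi} for $\delta<0$}

Write $(\alpha,\beta,\gamma)=-(a,b,c)$ and $d=\gamma-\beta$. By Lemma \ref{cone} and the hypothesis, for $\tau>0$,
\[
\alpha>\beta>0,\qquad w>\beta,\qquad d>0,\qquad D=1+w-\gamma>0 .
\]
In particular $X<0$. We first show that, for $\tau>0$,
\begin{equation}\label{Pi}
\Pi_1:=2y\alpha-(w+\beta)\beta>0\,,\qquad \Pi_2:=D(w+3y)-3y>0\,.
\end{equation}
Both hold near the horizon, where $\Pi_1/y\to(2-1/(2w_0))\alpha$ and $\Pi_2\to Dw_0$. At a zero of $\Pi_1$ we have $w+\beta>2y$, and so
\[
\dot\Pi_1=(w-\beta)(2\alpha+\beta)+(w+\beta-2y)d>0\,.
\]
At a zero of $\Pi_2$ we have $D<1$, and so
\[
\dot\Pi_2=3\beta+D\gamma+3(1-D)(\beta+2y)>0\,.
\]
This proves \eqref{Pi}.

For large $r$, Lemma \ref{decay} gives $\Psi\ge a^2-O(r^2|a|^3)>0$. So $\Phi>0$ for large $r$, by the argument used for $\delta>0$. Also $\Phi=wac>0$ at $\tau=0$. If the lemma fails, then $\Phi$ has a last zero, and $\Psi\le0$ there by \eqref{Phieq}. The rest of the proof takes place at this point.

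Put $\mu=w+2y\gamma/\alpha>w$, so that $X=-(1+\mu)\alpha$. Then $\Phi=0$ means
\[
\beta=\mu d\,,\qquad\gamma=(1+\mu)d\,,
\]
and $D>0$ gives $d<1$. We note the identity
\begin{equation}\label{id}
\gamma(w-\beta)=D\beta-(\mu-w)d\,.
\end{equation}
The inequality $\Psi\le0$ becomes
\begin{equation}\label{bad}
2\alpha\big(\alpha-\beta^2/y\big)\le d^2(\alpha-\beta-2\mu)\,.
\end{equation}
Since $\Pi_1>0$, the left side exceeds $\alpha\beta(w-\beta)/y$, which is positive. Hence $\alpha>2\mu$. Moreover, by \eqref{id},
\[
\frac{\alpha\beta(w-\beta)}y=d^2\Big(\frac{\alpha D\mu^2}{\gamma y}-2\mu\Big),
\]
so \eqref{bad} implies $\alpha\mu^2D/y<\gamma(\alpha-\beta)$. From $\Pi_2>0$ we get
\[
\frac Dy>\frac3{w+3y}\qquad\text{and}\qquad \gamma=1+w-D<\frac{w(1+w+3y)}{w+3y}\,.
\]
Therefore
\begin{equation}\label{bad2}
3\mu^2\alpha<w(1+w+3y)(\alpha-\beta)\,.
\end{equation}

Suppose that $\mu\ge\frac12$. Then $w(1+w)\le3\mu^2$. Also \eqref{bad} gives $\alpha-\beta^2/y<d^2/2\le\beta$, that is, $y(\alpha-\beta)<\beta^2$. As $w$ and $\beta$ are less than $\mu$, the right side of \eqref{bad2} is at most $3\mu^2(\alpha-\beta)+3\mu^2\beta=3\mu^2\alpha$. This is a contradiction.

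Suppose that $\mu<\frac12$. The constraint \eqref{con} reads $D\beta=(1-w-\mu)\alpha+w\gamma$. With \eqref{id} and $\alpha>2\mu$ we obtain
\[
2\mu(1-w-\mu)<(1-w-\mu)\alpha=(\mu-w)d-\beta\gamma<\mu-w\,.
\]
This says $(1-2\mu)(\mu+w)<0$, which is false. So $\Phi$ has no zero, and Lemma \ref{Phi} is proved. \qed

\end{document}
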